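# THE RELATION GAP AND WALL'S D(2) PROBLEM

Claude

*Autonomous unpublished manuscript*

**Abstract.** The group $\langle a,t \mid a^6,\ [a^2,ta^3t^{-1}]\rangle$ is not a one-relator group, although the relation module of this presentation is cyclic. This solves the relation gap problem. The group belongs to a family of virtually free groups defined by finite labelled graphs, and the standard presentation of such a group has a relation gap exactly when the graph contains a circuit. In that case we also construct a finite 3-complex which has cohomological dimension two but is not homotopy equivalent to any 2-complex. Thus Wall's D(2) problem has a negative answer.

## Introduction

Let $G=F/R$, where $F$ is a free group of finite rank. There are two ways to count the relations of $G$. One is the least number $d_F(R)$ of elements whose normal closure is $R$. The other is the least number $d_G(R/R')$ of generators of the *relation module* $R/R'$, on which $G$ acts by conjugation. Always $d_G(R/R')\le d_F(R)$. The first count is finite when $G$ is finitely presented, and the second when $G$ is of type $FP_2$. For kernels of maps onto abelian groups these two properties are governed by the invariants of Bieri, Neumann, Strebel and Renz [5], [6].

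Graph groups are where the two counts were first seen to differ. Meier and VanWyk [21] proved that a rational character of a graph group has finitely generated kernel precisely when its living subgraph is connected and dominating, and they began the study of the higher invariants. That study was completed by Bestvina and Brady [4] and by Meier, Meinert and VanWyk [20]. It produced kernels for which $d_G(R/R')$ is finite and $d_F(R)$ is infinite.

The *relation gap problem* asks whether the two counts can differ when both are finite; see [13]. Its topological companion was posed by Wall [23] in 1965. He showed that, for $n\ge 3$, a finite complex which is $n$-dimensional as far as homology and cohomology with local coefficients can tell is homotopy equivalent to a finite $n$-complex. The *D(2) problem* asks whether this also holds for $n=2$.

Both problems have a large literature. Dunwoody [11] found generators of a relation module which do not lift to defining relators. Candidates for a relation gap were given by Bridson and Tweedale, among free products [7] and among finite index subgroups of graph groups [8], and by Gruenberg and Linnell [12]. For these candidates the missing step is the lower bound on $d_F(R)$. In the other direction, Linton [18] proved that if $G$ is right orderable and $R/R'$ is cyclic, then $d_F(R)=1$. For the D(2) problem see [10], [17] and [19].

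We know of no earlier finite relation gap, and of no earlier finite counterexample to the D(2) problem. We construct both.

**Theorem 6.2.** *Let $q\ge3$ be odd. The presentation*
$$G_q=\langle\, a,t \mid a^{2q},\ [a^2,\,ta^qt^{-1}]\,\rangle$$
*has $d_G(R/R')=1$ and $d_F(R)=2$.* □

When $q=3$ the relation module is generated by the class of $ta^9t^{-1}a^4ta^{-9}t^{-1}a^2$.

In section 2 we attach a group $\Gamma\mathcal G$ to each finite connected graph $\mathcal G$ whose vertices are labelled by integers, with adjacent labels coprime. These groups are twisted graph products of finite cyclic groups, and $G_q$ comes from a circuit of length two. The presence of a gap can be read from the graph.

**Theorem 6.1.** *Let $\mathcal G$ be a labelled graph with $m$ edges, and let $G=F/R$ be the standard presentation of $\Gamma\mathcal G$. Then $d_F(R)=m+1$. The number $d_G(R/R')$ is $m+1$ if $\mathcal G$ is a tree, and is $m$ otherwise.* □

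Sections 2 and 3 give the upper bounds. The lower bound on $d_F(R)$ has two ingredients. In section 4 we use a living subgraph to compute the first homology of $\Gamma\mathcal G$ with coefficients in a character. In section 5 we show that if the second homology of a 2-complex vanishes for some finite-dimensional local system, then every element of finite order acts trivially on that system. This restriction depends on having an actual 2-complex, and not merely a chain complex of length two. That distinction settles Wall's problem in section 7.

**Theorem 7.1.** *If the labelled graph $\mathcal G$ contains a circuit, then there is a finite 3-complex $X$ with fundamental group $\Gamma\mathcal G$ which satisfies D(2) and is not homotopy equivalent to any 2-complex, finite or infinite. However, $X\vee S^2$ is homotopy equivalent to a finite 2-complex.* □

The last section gives consequences for Morse functions and for profinite presentations.

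Several of the tools are classical. The relator in Theorem 3.2 is modelled on Baumslag's group [2] and its relatives [3], [9]. Section 5 is Howie's method of towers of infinite cyclic covers [14], [15], run with twisted coefficients and combined with an observation going back to Adams [1]; see also [16]. The passage from a perfect normal subgroup to a D(2) complex is Quillen's plus construction, used as in [19]. The link between the two problems is explained in [7] and [13].

## 1. Relation modules and the D(2) condition

We write $[g,h]=ghg^{-1}h^{-1}$, and $\langle\!\langle S\rangle\!\rangle$ for the normal closure of $S$. The following standard remark lets us study relation modules by computing in groups.

**Lemma 1.1.** *Let $G=F/R$ and $r_1,\dots,r_k\in R$. Put $E=F/\langle\!\langle r_1,\dots,r_k\rangle\!\rangle$, and let $P$ be the kernel of $E\to G$. The classes of the $r_i$ generate the relation module if and only if $P$ is perfect.*

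*Proof.* The quotient of $R/R'$ by the submodule which they generate is $R/\langle\!\langle r_1,\dots,r_k\rangle\!\rangle R'=P/P'$. □

**Definition.** A finite connected complex $X$ satisfies *D(2)* if $H_i(\widetilde X;\mathbb Z)=0$ for all $i>2$ and $H^3(X;M)=0$ for every $\mathbb Z\pi_1X$-module $M$.

A *local system* will mean a local system $V$ of finite-dimensional vector spaces over a field. On a connected complex $X$ this is a representation of $\pi_1X$. We use the same letter for its pullbacks, and we put $h_i(X;V)=\dim H_i(X;V)$. If $X$ is finite, with Euler characteristic $e(X)$, then
$$\sum_i(-1)^i\,h_i(X;V)=e(X)\dim V.\tag{1}$$
The numbers $h_0$ and $h_1$ depend only on $\pi_1X$ and $V$. Since $H_0$ is the space of coinvariants, $h_0=\dim V$ only when the action is trivial.

A *multiplicative character* of $G$ is a homomorphism $\xi:G\to\mathbb C^*$. The corresponding one-dimensional local system is denoted $\mathbb C_\xi$.

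## 2. Presentations of twisted graph products

**Definition.** A *labelled graph* is a finite connected graph $\mathcal G$ with an integer $n_v\ge2$ assigned to each vertex $v$, such that the two ends of every edge have coprime labels. Multiple edges are allowed, and two edges with the same ends form a circuit.

Orient the edges and choose a maximal tree $T$. Let $F$ be the free group with a generator $x_v$ for each vertex $v$ and a generator $t_f$ for each edge $f\notin T$. Put $t_f=1$ for $f\in T$. For an edge $f$ from $v$ to $w$, written $f:v\to w$, put
$$z_f=t_f\,x_w\,t_f^{-1}.$$
The *standard presentation* of $\Gamma\mathcal G=F/R$ has the relators
$$x_v^{\,n_v}\quad\text{for each vertex }v,\qquad [x_v,z_f]\quad\text{for each edge }f:v\to w.$$
If $\mathcal G$ has $m$ edges, then $F$ has rank $m+1$. Reversing an edge amounts to inverting $t_f$, so we may orient the edges as we please.

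When $\mathcal G$ is a tree, $\Gamma\mathcal G$ is the quotient of the graph group on $\mathcal G$ by the powers $x_v^{n_v}$. In general it is the fundamental group of a graph of finite groups on the barycentric subdivision of $\mathcal G$, with $\mathbb Z/n_v$ at the vertex $v$ and $\mathbb Z/n_v\times\mathbb Z/n_w$ at the midpoint of $f:v\to w$. Hence it is virtually free.

**Example.** Let $\mathcal G$ have two vertices, labelled $2$ and $q$, joined by two edges. Then
$$\Gamma\mathcal G=\langle\, x,y,t\mid x^2,\ y^q,\ [y,x],\ [y,txt^{-1}]\,\rangle.$$
The first three relators define a cyclic group $\langle a\rangle$ of order $2q$, with $x=a^q$ and $y=a^2$. Therefore $\Gamma\mathcal G\cong G_q$.

From now on we fix a vertex $o$ and an orientation with the following two properties:

1. every vertex can be reached from $o$ by a directed path;
2. if $\mathcal G$ is not a tree, then $o$ lies on a directed circuit.

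To obtain these, begin with a circuit oriented cyclically and a vertex $o$ on it, or with any vertex $o$ if $\mathcal G$ is a tree. Add the other vertices one at a time, each along an edge directed towards the new vertex. Orient the remaining edges arbitrarily.

For each edge $f:v\to w$ define
$$\rho_f=(z_fx_v)^{n_w}\,x_v^{-n_w}.$$
This one relator will do the work of two, once $x_v$ is known to have the right order.

**Lemma 2.1.** *Let $p$ and $q$ be coprime, and let $x,z$ be elements of a group with $(zx)^p=x^p$. Then $x^p$ commutes with $z$. If $x^q$ also commutes with $z$, then $[x,z]=1$ and $z^p=1$.*

*Proof.* The element $x^p$ is a power of $x$ and of $zx$. It commutes with both, and hence with $z$. If $x^q$ commutes with $z$ as well, then so does $x$. The relation then reads $z^px^p=x^p$. □

**Proposition 2.2.** *The subgroup $R$ is the normal closure of $x_o^{n_o}$ and the $m$ words $\rho_f$.*

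*Proof.* These words lie in $R$. Conversely, work in the group which they define. If $x_v^{n_v}=1$ and $f:v\to w$ is an edge, then Lemma 2.1, with $p=n_w$ and $q=n_v$, gives $[x_v,z_f]=1$ and $x_w^{n_w}=1$. Following directed paths from $o$, we obtain $x_v^{n_v}=1$ for every vertex. The same step then gives $[x_v,z_f]=1$ for every edge. □

## 3. Perfect kernels

The relator $x_o^{n_o}$ serves only to start the chain of deductions in Proposition 2.2. When the chain closes up into a circuit, the relation module does not need it.

**Theorem 3.1.** *If $\mathcal G$ contains a circuit, then the classes of the $m$ words $\rho_f$ generate $R/R'$.*

*Proof.* Let $E$ be the quotient of $F$ by the $\rho_f$, and let $P$ be the kernel of $E\to\Gamma\mathcal G$. We work in $\overline E=E/P'$, in which $A=P/P'$ is an abelian normal subgroup. Put $s_v=x_v^{n_v}\in A$. By Proposition 2.2, $A$ is the normal closure of $s_o$. So by Lemma 1.1 it is enough to prove that $s_o=1$.

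Since $A$ is abelian and normal, an element of $A$ whose $n$th power is trivial has a normal closure of exponent dividing $n$.

Let $f:v\to w$ be an edge, and put $c_f=[z_f,s_v]$. The elements $z_fs_vz_f^{-1}$ and $s_v$ commute, so
$$c_f^{\,n_w}=[z_f,\,s_v^{\,n_w}].$$
Now $s_v^{n_w}$ is a power of $x_v^{n_w}$, which commutes with $z_f$ by Lemma 2.1. Hence $c_f^{n_w}=1$.

In $\overline E/\langle\!\langle c_f\rangle\!\rangle$ the element $x_v^{n_v}$ commutes with $z_f$, so Lemma 2.1 shows that $s_w$ is trivial there. Thus $s_w\in\langle\!\langle c_f\rangle\!\rangle$. We conclude that, for every edge $v\to w$,
$$s_w^{\,n_w}=1\qquad\text{and}\qquad s_w\in\langle\!\langle s_v\rangle\!\rangle.\tag{2}$$

Take $v\to o$ to be the last edge of a directed circuit through $o$. The vertex $v$ is itself the terminal vertex of an edge, so $s_v^{n_v}=1$ by (2). Therefore $\langle\!\langle s_v\rangle\!\rangle$ has exponent dividing $n_v$. Applying (2) to $v\to o$ gives both $s_o^{n_o}=1$ and $s_o^{n_v}=1$. The two labels are coprime, so $s_o=1$. □

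For the groups $G_q$ we can do the same with two generators and a single relator. The argument allows arbitrary words in place of the generators.

**Theorem 3.2.** *Let $F$ be a free group, let $a,w\in F$, and let $q=2l-1\ge3$. Put*
$$y=a^2,\qquad u=wa^qw^{-1},\qquad R=\langle\!\langle\, a^{2q},\ [y,u]\,\rangle\!\rangle,\qquad r=u^q\,y^{l}\,u^{-q}\,y^{l-1}.$$
*Then $R=\langle\!\langle r,a^{2q}\rangle\!\rangle$, and the class of $r$ generates the relation module $R/R'$.*

*Proof.* Modulo $a^{2q}$ we have $u^q=u$ and $y^{l-1}=y^{-l}$, so $r$ becomes $[u,y^l]$. Since $y^q=1$ and $l$ is prime to $q$, this is trivial exactly when $[y,u]$ is. This proves the first assertion.

Now work in $F/\langle\!\langle r\rangle\!\rangle R'$, where the image of $R$ is abelian. Put $s=y^q=a^{2q}$ and $v=u^q$. By Lemma 1.1 we must show that $s=1$.

The relation $r=1$ says that $vy^lv^{-1}=y^{1-l}$. Applying it twice gives
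$$v^2\,y^{\,l^2}\,v^{-2}=y^{(l-1)^2}.\tag{3}$$
Note that $l^2-(l-1)^2=q$, and that $v^2=ws^qw^{-1}$.

Both $v^2$ and $s$ lie in the image of $R$, so they commute. Raising (3) to the power $q$ therefore gives $s^{l^2}=s^{(l-1)^2}$, that is, $s^q=1$. It follows that $v^2=1$. Now (3) itself says that $y^q=1$. □

**Example.** For $q=3$ the theorem can also be checked inside the module. Let $Y$, $U$ and $K$ be the classes of $y^3$, $u^2$ and $[y,u]$. Then $yY=Y$, $uU=U$ and $U=wY$. Expanding $[y^3,u]$ and $[y,u^2]$ gives
$$(1+y+y^2)K=(1-u)Y,\qquad (1+u)K=(y-1)U.$$
The conjugate $yu^3y^2u^{-3}$ of $r$ has class $\rho=K+uY+(y-1)U$, and
$$(1+y+y^2)\rho=(1+2u)Y,\qquad (1+u)\rho=(1+u)Y+3(y-1)U.$$
Modulo $\rho$, the first equation gives $(1+2u)Y=0$. Multiplying by $2u-1$ gives $3Y=0$, and so $3U=0$. The second equation then gives $(1+u)Y=0$. Hence $Y=0$, and then $U=K=0$.

## 4. Characters and living subgraphs

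We adapt the living subgraph of [21] to multiplicative characters.

**Definition.** Let $\xi$ be a multiplicative character of $\Gamma\mathcal G$. A vertex $v$ is *living* if $\xi(x_v)\ne1$, and *dead* otherwise. The *living subgraph* $\mathcal L(\xi)$ is the full subgraph on the living vertices.

**Proposition 4.1.** *If $\mathcal L(\xi)$ is not empty, then*
$$h_0(\Gamma\mathcal G;\mathbb C_\xi)=0\qquad\text{and}\qquad h_1(\Gamma\mathcal G;\mathbb C_\xi)=e(\mathcal L(\xi))-e(\mathcal G).$$

*Proof.* The first statement holds because $\xi$ is non-trivial. Homology with coefficients in $\mathbb C_\xi$ is dual to cohomology with coefficients in $\mathbb C_{\xi^{-1}}$, and $\xi^{-1}$ has the same living subgraph as $\xi$. So it suffices to prove the formula for $\dim H^1(\Gamma\mathcal G;\mathbb C_\xi)$.

A derivation $c:F\to\mathbb C_\xi$, meaning a map with $c(gh)=c(g)+\xi(g)c(h)$, may be prescribed freely on the generators. It descends to $\Gamma\mathcal G$ exactly when it vanishes on the standard relators.

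The relator $x_v^{n_v}$ imposes no condition if $v$ is living, and it imposes $c(x_v)=0$ if $v$ is dead. For an edge $f:v\to w$, the relator $[x_v,z_f]$ imposes
$$(1-\xi(x_w))\,c(x_v)+(\xi(x_v)-1)\Big(\xi(t_f)\,c(x_w)+(1-\xi(x_w))\,c(t_f)\Big)=0.$$
If either end of $f$ is dead, this follows from the conditions at the vertices.

The equations belonging to the edges of $\mathcal L(\xi)$ are independent. Indeed, if such an edge $f$ is not in $T$, then $c(t_f)$ has a non-zero coefficient in its equation and appears in no other. If $f$ is in $T$, the equation involves only $c(x_v)$ and $c(x_w)$, both with non-zero coefficients, and these edges form a forest.

There is one unknown for each living vertex, and there are $1-e(\mathcal G)$ unknowns $c(t_f)$. So the derivations of $\Gamma\mathcal G$ form a space of dimension $e(\mathcal L(\xi))+1-e(\mathcal G)$. The inner derivations form a line in it. □

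**Corollary 4.2.** *Define $\xi_0$ by $\xi_0(x_v)=\exp(2\pi i/n_v)$ and $\xi_0(t_f)=1$. Then $h_0(\Gamma\mathcal G;\mathbb C_{\xi_0})=h_1(\Gamma\mathcal G;\mathbb C_{\xi_0})=0$, and $\xi_0$ is non-trivial on an element of finite order.*

*Proof.* Here $\mathcal L(\xi_0)=\mathcal G$, and each $x_v$ has finite order. □

## 5. Towers of infinite cyclic covers

The vanishing of second homology survives both of the steps from which a tower is built.

**Lemma 5.1.** *Let $Y$ be a complex of dimension at most two, and let $V$ be a local system with $H_2(Y;V)=0$.*

1. *If $Y_1$ is a subcomplex of $Y$, then $H_2(Y_1;V)=0$.*
2. *If $Y$ is finite and $\widehat Y\to Y$ is an infinite cyclic cover, then $H_2(\widehat Y;V)=0$.*

*Proof.* There are no 3-cells, so $H_2$ is the space of 2-cycles. This proves the first statement.

For the second, let $k$ be the ground field and let $\tau$ generate the deck group. The chain complex $C_*(\widehat Y;V)$ consists of finitely generated free $k[\tau^{\pm1}]$-modules, and setting $\tau=1$ recovers $C_*(Y;V)$. Suppose that it contains a non-zero 2-cycle. Divide this cycle by the highest power of $\tau-1$ which divides all its coordinates. The result is still a cycle, and its image in $C_2(Y;V)$ is non-zero. This is a contradiction. □

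**Theorem 5.2.** *Let $X$ be a connected 2-complex, not necessarily finite, and let $V$ be a local system with $H_2(X;V)=0$. Then every finitely generated subgroup $A\le\pi_1X$ with finite abelianization acts trivially on $V$. In particular, every element of finite order acts trivially on $V$.*

*Proof.* A 2-complex is homotopy equivalent to a simplicial complex of dimension at most two, so we may assume that $X$ is simplicial.

Finitely many of the relations of $A$ suffice to make its abelianization finite. Hence there is a finite connected simplicial complex $S$, with $H_1(S;\mathbb Z)$ finite, and a map $\phi:S\to X$ with $\phi_*(\pi_1S)=A$. After subdividing $S$ we may take $\phi$ to be simplicial.

Consider factorizations of $\phi$ into simplicial maps
$$S\xrightarrow{\ \psi\ }Y\longrightarrow X$$
in which $\psi$ is onto, $\dim Y\le2$, and $H_2(Y;V)=0$. By Lemma 5.1, $Y=\phi(S)$ gives one such factorization. In any of them $Y$ is connected and has at most as many vertices as $S$. Choose one for which $Y$ has as many vertices as possible.

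**Claim.** The group $\pi_1Y$ has no map onto $\mathbb Z$.

*Proof of Claim.* Suppose that $\chi$ is such a map, and let $\widehat Y\to Y$ be the corresponding connected infinite cyclic cover. Since $H_1(S;\mathbb Z)$ is finite, $\chi\circ\psi_*=0$. So $\psi$ lifts to a simplicial map $\widehat\psi:S\to\widehat Y$.

Put $Y_1=\widehat\psi(S)$. By the two parts of Lemma 5.1, $H_2(Y_1;V)=0$. Thus $S\to Y_1\to X$ is another factorization of the kind considered. The projection $Y_1\to Y$ is onto, so by maximality it is a bijection on vertices. A simplicial map which is onto and is bijective on vertices is an isomorphism. Its inverse is then a section of $\widehat Y\to Y$. A connected cover with more than one sheet has no section, and the claim follows.

By the claim the first rational Betti number of $Y$ is zero, so $e(Y)\ge1$. Since $h_2(Y;V)=0$, formula (1) gives
$$h_0(Y;V)\ \ge\ h_0(Y;V)-h_1(Y;V)\ =\ e(Y)\dim V\ \ge\ \dim V.$$
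Therefore $\pi_1Y$ acts trivially on $V$. Its image in $\pi_1X$ contains $A$. □

**Corollary 5.3.** *Suppose that $G$ has a multiplicative character $\xi$ which is non-trivial on some element of finite order, and that $H_1(G;\mathbb C_\xi)=0$. Then every finite presentation of $G$ has at least as many relators as generators.*

*Proof.* Let $X$ be the complex of a presentation with $g$ generators and $k$ relators. With coefficients in $\mathbb C_\xi$ we have $h_0=h_1=0$, so (1) gives $1-g+k=h_2(X;\mathbb C_\xi)$. By Theorem 5.2 this number is at least $1$. □

## 6. Relation gaps

**Theorem 6.1.** *Let $\mathcal G$ be a labelled graph with $m$ edges, and let $G=F/R$ be the standard presentation of $\Gamma\mathcal G$. Then $d_F(R)=m+1$. The number $d_G(R/R')$ is $m+1$ if $\mathcal G$ is a tree, and is $m$ otherwise.*

*Proof.* Proposition 2.2 gives $d_F(R)\le m+1$. Since $F$ has rank $m+1$, Corollaries 4.2 and 5.3 give the reverse inequality.

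Suppose that the classes of $r_1,\dots,r_k$ generate $R/R'$. A derivation $F\to\mathbb C_{\xi_0}$ induces a module homomorphism on $R/R'$, so it vanishes on $R$ as soon as it vanishes on the $r_i$. The derivations of $F$ form a space of dimension $m+1$. By the proof of Proposition 4.1, those which vanish on $R$ form a line. Hence $k\ge m$. If $\mathcal G$ contains a circuit, Theorem 3.1 shows that this bound is attained.

If $\mathcal G$ is a tree, then $G$ has finite abelianization. The images of the $r_i$ then generate a subgroup of finite index in $F/F'$, so $k\ge m+1$. Proposition 2.2 shows that this bound is attained. □

**Theorem 6.2.** *Let $q\ge3$ be odd. The presentation*
$$G_q=\langle\, a,t \mid a^{2q},\ [a^2,\,ta^qt^{-1}]\,\rangle$$
*has $d_G(R/R')=1$ and $d_F(R)=2$.*

*Proof.* The relation module is non-zero, and it is cyclic by Theorem 3.2 with $w=t$. By the example in section 2, $G_q$ is one of the groups $\Gamma\mathcal G$. Corollaries 4.2 and 5.3 therefore show that a presentation of $G_q$ on two generators needs at least two relators. □

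Thus every pair $(k,k+1)$ with $k\ge1$ occurs as $(d_G(R/R'),\,d_F(R))$.

When the relation module is cyclic, the lower bound can also be taken from the theory of one-relator groups. This gives a second proof of Theorem 6.2, independent of sections 4 and 5, and many more examples. We use Newman's theorem [22] that in a one-relator group with torsion the centralizer of every non-trivial element is cyclic.

**Proposition 6.3.** *In Theorem 3.2, suppose that $F$ has finite rank, that $a$ belongs to a basis of $F$, and that $w\notin\langle\!\langle a\rangle\!\rangle$. Then $G=F/R$ has $d_G(R/R')=1$ and $d_F(R)=2$.*

*Proof.* It remains only to show that $G$ is not a one-relator group. Write $F=\langle a\rangle*F_0$. Killing $F_0$ maps $G$ onto $\mathbb Z/2q$, so $a$ has order $2q$ in $G$. Killing $a^2$ maps $G$ onto $(\mathbb Z/2)*F_0$. The image of $w$ lies outside the factor $\mathbb Z/2$, so it does not commute with the image of $a^q$.

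It follows that $a^q$ and $wa^qw^{-1}$ are distinct involutions in $G$. Both commute with $a^2\ne1$. So $G$ has torsion and the centralizer of $a^2$ is not cyclic. □

## 7. The D(2) problem

**Theorem 7.1.** *If the labelled graph $\mathcal G$ contains a circuit, then there is a finite 3-complex $X$ with fundamental group $\Gamma\mathcal G$ which satisfies D(2) and is not homotopy equivalent to any 2-complex, finite or infinite. However, $X\vee S^2$ is homotopy equivalent to a finite 2-complex.*

*Proof.* Write $G=\Gamma\mathcal G$. Let $Y$ be the complex of the presentation with the $m+1$ standard generators and the $m$ relators $\rho_f$, so that $e(Y)=0$. Attach a 2-cell $\sigma$ along $s=x_o^{n_o}$ to obtain a complex $Z$. By Proposition 2.2, $\pi_1Z=G$.

The preimage $\widehat Y$ of $Y$ in the universal cover $\widetilde Z$ is the cover corresponding to the kernel $P$ of $\pi_1Y\to G$. By Theorem 3.1 and Lemma 1.1, $H_1(\widehat Y;\mathbb Z)=P/P'=0$. Hence, for a lift $\widetilde\sigma$ of $\sigma$, there is a chain $c\in C_2(\widehat Y)$ with $\partial c=\partial\widetilde\sigma$. By the Hurewicz theorem the cycle $\widetilde\sigma-c$ is represented by a map $S^2\to Z$. Let $X$ be obtained by attaching a 3-cell along this map. Then $\pi_1X=G$ and $e(X)=0$.

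The relative chain complex $C_*(\widetilde X,\widehat Y)$ consists of a copy of $\mathbb ZG$ in each of degrees $3$ and $2$, and its boundary map is an isomorphism. So the inclusion
$$C_*(\widehat Y)\longrightarrow C_*(\widetilde X)$$
is a chain homotopy equivalence of free $\mathbb ZG$-complexes. The complex on the left vanishes above degree two. Therefore $X$ satisfies D(2), and $h_3(X;\mathbb C_{\xi_0})=0$.

By Corollary 4.2, $h_0(X;\mathbb C_{\xi_0})=h_1(X;\mathbb C_{\xi_0})=0$. Formula (1) now gives
$$H_2(X;\mathbb C_{\xi_0})=0.\tag{4}$$
A 2-complex homotopy equivalent to $X$ would also satisfy (4). This contradicts Theorem 5.2, since $x_o$ has finite order and $\xi_0(x_o)\ne1$.

Finally, attach a second 2-cell $\sigma'$ to $X$ along $s$. As $s$ is null-homotopic in $X$, we have $X\cup\sigma'\simeq X\vee S^2$. The inclusion of the 2-complex $Y\cup\sigma'$ in $X\cup\sigma'$ is an isomorphism on fundamental groups. The relative chain complex of the universal covers is the acyclic one found above. By Whitehead's theorem this inclusion is a homotopy equivalence. □

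**Example.** The same proof applies to the presentation in Theorem 3.2. For $G_3$ it gives a counterexample with six cells, namely the complex of
$$\langle\, a,t\mid ta^9t^{-1}a^4ta^{-9}t^{-1}a^2,\ \ a^6\,\rangle$$
together with one 3-cell.

An *algebraic 2-complex* over $G$ is an exact sequence $C_2\to C_1\to C_0\to\mathbb Z\to0$ in which the $C_i$ are finitely generated free $\mathbb ZG$-modules. The *realization problem* [17] asks whether each one is chain homotopy equivalent to the chain complex of the universal cover of a 2-complex with fundamental group $G$.

**Corollary 7.2.** *Over $G_q$ there is an algebraic 2-complex*
$$\mathbb ZG_q\longrightarrow(\mathbb ZG_q)^2\longrightarrow\mathbb ZG_q\longrightarrow\mathbb Z\longrightarrow0$$
*which is not realized by any 2-complex.*

*Proof.* Take $C_*(\widehat Y)$, where $Y$ is the complex of $\langle a,t\mid r\rangle$ and $r$ is as in Theorem 3.2 with $w=t$. A 2-complex realizing it would satisfy (4), contrary to Theorem 5.2. □

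## 8. Further consequences

Let $X$ be as in Theorem 7.1. One 2-sphere removes the obstruction, but a complex with no rational second homology cannot.

**Proposition 8.1.** *If $W$ is a connected complex with $H_2(W;\mathbb Q)=0$, then $X\vee W$ is not homotopy equivalent to a 2-complex.*

*Proof.* Extend $\xi_0$ trivially over $\pi_1W$. By (4) and the Mayer–Vietoris sequence, $H_2(X\vee W;\mathbb C_{\xi_0})=0$. Now apply Theorem 5.2. □

The obstruction also forces critical points of index three where there is no third cohomology to require them.

**Proposition 8.2.** *For each $n\ge7$ there is a closed smooth $n$-manifold $N$ such that $H^3(N;M)=0$ for every $\mathbb Z\pi_1N$-module $M$, and yet every Morse function on $N$ has a critical point of index three.*

*Proof.* Replace $X$ by a homotopy equivalent finite simplicial 3-complex, and embed this in $\mathbb R^{n+1}$. Let $N$ be the boundary of a smooth regular neighbourhood. By general position the natural map $N\to X$ is $(n-3)$-connected. So it induces isomorphisms on $\pi_1$, and on homology and cohomology with any coefficients in degrees at most three. This proves the first statement.

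A Morse function with no critical point of index three would make $N$ homotopy equivalent to a complex without 3-cells. The 2-skeleton of that complex would have fundamental group $\Gamma\mathcal G$ and would satisfy (4). This contradicts Theorem 5.2. □

Finite quotients do not detect the gap either. The proof uses a least prime divisor, as in Baumslag's example [2].

**Proposition 8.3.** *The virtually free group $G_q$ has the same profinite completion as the one-relator group $\langle a,t\mid r\rangle$, where $r$ is as in Theorem 3.2 with $w=t$.*

*Proof.* Suppose that elements $a,t$ of a finite group satisfy $r=1$, and let $n$ be the order of $y=a^2$. By Theorem 3.2 it suffices to show that $n$ divides $q$.

The elements $y^l$ and $y^{1-l}$ are conjugate, so $\gcd(n,l)=\gcd(n,l-1)$. Both numbers are therefore $1$, and in particular $n$ is odd. By (3), conjugation by $v^2$ raises $y$ to a power $k$ with
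$$(1-k)\,l^2\equiv q \pmod n.$$
Since $v^2$ is conjugate to $y^{q^2}$, the multiplicative order of $k$ modulo $n$ divides $n'=n/\gcd(n,q^2)$.

Suppose that $n$ does not divide $q$. Let $p$ be the least prime whose exponent $b$ in $n$ exceeds its exponent $c$ in $q$. No smaller prime divides $n'$, so the order of $k$ modulo $p^b$ is a power of $p$. Hence $k\equiv1\pmod p$, and so $c\ge1$.

The congruence above shows that $p^c$ is the exact power of $p$ dividing $k-1$. As $p$ is odd, the order of $k$ modulo $p^b$ is $p^{b-c}$. But the exponent of $p$ in $n'$ is $\max(b-2c,0)$, which is less than $b-c$. This is a contradiction. □

All the gaps found here are equal to one, and all the groups which have them are infinite and contain torsion. We do not know whether finite gaps can be arbitrarily large, or whether they occur for finite groups or for torsion-free groups. The method also does not decide the candidates in [7] and [8].
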